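\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\la}{\lambda}
\newcommand{\e}{\varepsilon}
\newcommand{\lcal}{\mathcal{L}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Op}{Op}

\begin{document}

\title[Almost focal points and sup-norms]
{Almost focal points and effective sup-norm bounds for eigenfunctions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an effective form of the Sogge--Zelditch sup-norm theorem for compact
real analytic manifolds. Spectral clusters of shrinking width are bounded at a
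point by a Perron--Frobenius sum over the times at which all geodesics from that
point almost refocus. If $\pi_1(M)$ is infinite, or the universal cover does not
have the cohomology of a compact rank one symmetric space, there are no such
times. Every analytic metric on $M$ then satisfies
$\|e_\la\|_\infty=O(\la^{\frac{n-1}2}/\sqrt{\log\log\log\la})$, with a matching
gain in the pointwise Weyl law. We also construct, for each $n\ge3$, analytic
metrics on $S^n$ with eigenfunctions of maximal growth and no pole. This disproves
a conjecture of Sogge, Toth and Zelditch.
\end{abstract}

\maketitle

\section{Introduction and main results}

Let $(M,g)$ be a compact connected Riemannian manifold without boundary, of
dimension $n\ge2$. Let $\{e_j\}$ be a real orthonormal basis of eigenfunctions of
$P=\sqrt{-\Delta}$, with eigenvalues $\la_j$, and let $\chi_{[\la,\la+\delta]}$
denote the spectral projections of $P$. The universal sup-norm estimate is
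\begin{equation}\label{univ}
\|\chi_{[\la,\la+1]}\|^2_{L^2\to L^\infty}
=\sup_{x\in M}\sum_{\la_j\in[\la,\la+1]}e_j(x)^2\le C(1+\la)^{n-1}.
\end{equation}
We identify $S^*M$ with the unit tangent bundle and give it the Sasaki metric. We
write $\Phi_t$ for the geodesic flow and $\gamma_\xi$ for the geodesic with initial
direction $\xi$. Surface measure on $S^*_xM$ is normalized to have mass one.

A point $x$ is \emph{self-focal} if $\Phi_\ell(S^*_xM)=S^*_xM$ for some $\ell>0$.
For the least such $\ell$, the restriction of $\Phi_\ell$ to $S^*_xM$ is the first
return map $\eta_x$. If $J_x$ is its Jacobian, the Perron--Frobenius operator
$U_xf=\sqrt{J_x}\,f\circ\eta_x$ is unitary on $L^2(S^*_xM)$. The point is
\emph{dissipative} if $U_x$ fixes no nonzero function. Building on
\cite{Sa,SZ1,STZ}, Sogge and Zelditch \cite{SZ2} proved that for real analytic $g$
\begin{equation}\label{small}
\|\chi_{[\la,\la+o(1)]}\|_{L^2\to L^\infty}=o(\la^{\frac{n-1}2})
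\end{equation}
holds exactly when all self-focal points are dissipative. Galkowski \cite{Ga}
extended the sufficiency of this condition to smooth metrics.

These results give no rate in \eqref{small}. A gain of $(\log\la)^{-1/2}$ is known
when there are no conjugate points \cite{Be,Bo}, for Riemannian products, and under
quantitative hypotheses on looping geodesics \cite{CG1,CG2}; see also \cite{Vo} and
the recent paper \cite{Zh}. All of these restrict the geometry or the dynamics. To
our knowledge no rate was known for general analytic metrics on any manifold, even
the two-torus. We obtain one by measuring how close a point is to being self-focal.
Let $\iota$ be the smaller of $1$ and the injectivity radius.

\begin{definition}
Let $J(x,t,\xi)$ be the Jacobian of the embedding $\Phi_t:S^*_xM\to S^*M$, and put
$$\kappa(x,t)=\max_{\xi\in S^*_xM}d_g(x,\gamma_\xi(t)),\qquad
m(x,t)=\int_{S^*_xM}\sqrt{J(x,t,\xi)}\,d\xi .$$
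We call $t$ an \emph{$\e$-focal time} of $x$ if $\kappa(x,t)\le\e$. Let
$\Theta_T(x,\e)$ be the maximum of $\sum_i m(x,t_i)$ over all $\iota$-separated
sets $\{t_i\}\subset[\iota,T]$ of $\e$-focal times. It is zero if there are no such
times.
\end{definition}

The zeros of $\kappa(x,\cdot)$ form a discrete subgroup of $\R$. Hence
$\Theta_T(x,0)=0$ unless $x$ is self-focal, in which case
\begin{equation}\label{theta0}
\Theta_T(x,0)=\sum_{1\le\nu\le T/\ell}\langle U_x^\nu1,1\rangle .
\end{equation}
We shall use the notation
$$\log_3\la=\log\log\log\la,\qquad \e_\la=e^{-\sqrt{\log\la}},\qquad
N(x,\la)=\sum_{\la_j\le\la}e_j(x)^2,$$
and write $\omega_n$ for the volume of the unit ball in $\R^n$. The first theorem
applies to every analytic manifold.

\begin{theorem}\label{main}
Let $(M,g)$ be real analytic. There are constants $c,C,\Lambda>0$ such that, for
$\la\ge\Lambda$, $1\le T\le c\log_3\la$ and $x\in M$,
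\begin{equation}\label{cluster}
\sum_{|\la_j-\la|\le1/T}e_j(x)^2\le
\frac{C\la^{n-1}}T\bigl(1+\Theta_T(x,\e_\la)\bigr).
\end{equation}
If $\Theta_T(x,\e_\la)=0$, then also
\begin{equation}\label{weyl}
|N(x,\la)-(2\pi)^{-n}\omega_n\la^n|\le C\la^{n-1}/T .
\end{equation}
\end{theorem}

The upper bound of \cite{SZ2} is the case of fixed $T$. Indeed, suppose that
\eqref{small} fails along points $x_k\to x$ and frequencies tending to infinity.
By compactness $\Theta_T$ is upper semicontinuous in $(x,\e)$, so \eqref{cluster}
shows that $T^{-1}(1+\Theta_T(x,0))$ is bounded below as $T\to\infty$. By
\eqref{theta0} and von Neumann's ergodic theorem, $x$ is self-focal and not
dissipative.

On most manifolds the term $\Theta_T$ vanishes for topological reasons. Consider
the condition
\begin{equation}\label{top}
\parbox{0.82\textwidth}{either $\pi_1(M)$ is infinite, or the integral cohomology
ring of the universal cover is not that of a compact rank one symmetric space.}
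\end{equation}

\begin{theorem}\label{rate}
If $M$ satisfies \eqref{top}, then for every real analytic metric on $M$
\begin{equation}\label{weyl3}
N(x,\la)=(2\pi)^{-n}\omega_n\la^n+O\bigl(\la^{n-1}/\log_3\la\bigr),
\end{equation}
uniformly in $x$. Consequently, for large $\la$ and $0\le\delta\le1$,
\begin{equation}\label{sup3}
\|\chi_{[\la,\la+\delta]}\|_{L^2\to L^\infty}\le
C\la^{\frac{n-1}2}\bigl(\delta+1/\log_3\la\bigr)^{\frac12},
\end{equation}
and in particular
$\|e_j\|_{L^\infty}=O\bigl(\la_j^{\frac{n-1}2}/\sqrt{\log_3\la_j}\bigr)$.
\end{theorem}

This replaces the $o$-bound of \cite{SZ1,SZ2} by a rate whose form does not depend
on the metric. It applies, for example, to all analytic metrics on tori and on
$S^p\times S^q$. In dimensions two and three the hypothesis is optimal. There
\eqref{top} excludes only the spherical space forms (by Perelman's theorem when
$n=3$), and their round metrics violate \eqref{small}.

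\subsection{Self-focal points and poles}

A \emph{pole} is a point through which all geodesics are smoothly closed. Sogge,
Toth and Zelditch \cite[\S1]{STZ} conjectured that eigenfunctions can have maximal
growth only if there is a pole, or at least a point through which a positive
measure of geodesics are closed. This was proved for analytic surfaces in
\cite{SZ3}. In \cite{SZ2} it is proposed, as a way to sharpen the main theorem,
that every non-dissipative self-focal point may be a pole. Gomes and Zelditch
\cite{GZ} found non-polar self-focal points on some ellipsoids of higher dimension,
and they list the conjecture as open. We show that it is false in every dimension
above two.

\begin{theorem}\label{example}
For each $n\ge3$ there are real analytic metrics on $S^n$, arbitrarily close to the
round metric, with the following properties.
\begin{enumerate}
\item A sequence of $L^2$-normalized eigenfunctions satisfies
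$\|e_\la\|_{L^\infty}\ge c\la^{\frac{n-1}2}$ with $c>0$.
\item At every point, the directions of smoothly closed geodesics have measure zero.
\item All points of an embedded $S^{n-2}$ are self-focal with first return time
$2\pi$. Their first return maps preserve surface measure and have infinite order.
\end{enumerate}
\end{theorem}

Thus the Perron--Frobenius operators in \cite{SZ2} and in Theorem~\ref{main} cannot
be replaced by a condition on closed geodesics, even for exact eigenfunctions.

\subsection{Outline of the proof of Theorems \ref{main} and \ref{rate}}\label{outline}

The proof rests on three propositions. The first is a quantitative version of the
dichotomy of \cite{SZ1}, by which either almost no geodesic from $x$ loops or all
of them do. For a compact interval $I$, put
$$\lcal_x(I,r)=\{\xi\in S^*_xM:\ d_g(x,\gamma_\xi(t))\le r\ \text{for some } t\in I\}.$$

\begin{proposition}\label{rigid}
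Let $g$ be real analytic. There is a constant $C_1$ with the following property.
Let $T\ge1$, $0<r<1$, and let $I\subset[0,T]$ have length at most $\iota/10$. If
$|\lcal_x(I,r)|\ge e^{-T}$, then for some $\ell\in I$
$$\kappa(x,\ell)\le C_1\,r^{\exp(-e^{C_1T})}.$$
\end{proposition}

The double exponential is the source of the triple logarithm. The second
proposition bounds the contribution of one short time interval to the wave kernel.
Our convention is $\hat\phi(s)=\int\phi(t)e^{-its}dt$.

\begin{proposition}\label{window}
Let $g$ be real analytic. There are $c,C,\Lambda>0$ with the following property.
Let $\la\ge\Lambda$, $1\le T\le c\log_3\la$ and $|\mu-\la|\le1$. Let
$I\subset[0,T]$ have length at most $\iota/10$, and let $\phi\in C^\infty_0(I)$
satisfy $\|\phi\|_{C^{n+1}}\le1$. Then
$$\Bigl|\sum_j\hat\phi(\la_j-\mu)e_j(x)^2\Bigr|\le C\la^{n-1}(e^{-T/2}+m_I).$$
Here $m_I=0$ if $I$ contains no $\e_\la$-focal time of $x$. Otherwise
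$m_I=m(x,\ell)$, where $\ell$ is any such time in $I$.
\end{proposition}

The third is a stable form of the Bott--Samelson theorem. It does not use
analyticity.

\begin{proposition}\label{stable}
If $M$ satisfies \eqref{top}, there is a constant $C_2=C_2(M,g)$ such that
$\kappa(x,t)>e^{-C_2T}$ whenever $x\in M$, $T\ge1$ and $\iota\le t\le T$.
\end{proposition}

We first deduce \eqref{cluster}. Put $\tau=\iota/20$ and
$I_k=[(k-1)\tau,(k+1)\tau]$. Fix even real functions $h_k(t)=h(t/\tau-k)$, in the
sense that $h$ is even and real, with $h\in C_0^\infty(-1,1)$ and $\sum_kh_k=1$.
Fix an even $\rho\in\mathcal S(\R)$ with $\rho\ge0$, $\rho\ge1$ on $[-1,1]$ and
$\supp\hat\rho\subset(-\frac12,\frac12)$. With $\phi_k(t)=\hat\rho(t/T)h_k(t)$ we have
$$\sum_{|\la_j-\mu|\le1/T}e_j(x)^2\le\sum_j\rho(T(\la_j-\mu))e_j(x)^2
=\frac1{2\pi T}\sum_k\sum_j\hat\phi_k(\la_j-\mu)e_j(x)^2 .$$
Only $O(T)$ of the $\phi_k$ are nonzero. They are uniformly bounded in $C^{n+1}$,
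and the corresponding $I_k$ lie in $[-T,T]$. The terms with $|k|\le1$ are
$O(\la^{n-1})$ by \eqref{univ}. The terms $k$ and $-k$ are complex conjugates, and
for $k\ge2$ we apply Proposition~\ref{window}.

Since $\kappa(x,t)=t$ on $[0,\iota]$ and $\e_\la<\tau$, the $\e_\la$-focal times
that occur lie in $[\iota,T]$. Those belonging to one residue class of $k$ modulo
$22$ are $\iota$-separated. Hence $\sum_{k\ge2}m_{I_k}\le22\,\Theta_T(x,\e_\la)$.
As $Te^{-T/2}\le1$, we obtain
\begin{equation}\label{clustermu}
\sum_{|\la_j-\mu|\le1/T}e_j(x)^2\le
\frac{C\la^{n-1}}T\bigl(1+\Theta_T(x,\e_\la)\bigr),\qquad|\mu-\la|\le1,
\end{equation}
which contains \eqref{cluster}. The bound \eqref{weyl} is proved in \S\ref{secweyl}.

For Theorem~\ref{rate}, take $T=c\log_3\la$. Then $e^{-C_2T}$ is a negative power
of $\log\log\la$, so it exceeds $\e_\la$ for large $\la$. Proposition~\ref{stable}
gives $\Theta_T(x,\e_\la)=0$ for all $x$, and \eqref{weyl} becomes \eqref{weyl3}.
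Taking differences in \eqref{weyl3} gives \eqref{sup3}.

\subsection{Generalization to quasi-modes}

The same gain holds for approximate eigenfunctions.

\begin{corollary}\label{quasi}
Under the hypotheses of Theorem~\ref{rate}, let $\la$ be large and $T=\log_3\la$.
Then for $u\in H^2(M)$,
$$\|\chi_{[0,2\la]}u\|_{L^\infty}\le C\la^{\frac{n-1}2}
\Bigl(T^{-\frac12}\|u\|_{L^2}+T^{\frac12}\la^{-1}\|(\Delta+\la^2)u\|_{L^2}\Bigr).$$
\end{corollary}

\subsection{Potential further improvements}

We do not claim that $\log_3\la$ is optimal. In the special geometries mentioned
above one has $\log\la$, and we do not know whether this holds for all analytic
metrics under \eqref{top}. When \eqref{top} fails, Theorem~\ref{main} yields a rate
only in combination with a bound for $\Theta_T$. We do not prove that dissipativity
alone implies a rate independent of the metric. The difficulty is that there might
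be $\e$-focal times with $\e$ extremely small compared with the time.

\subsection{Organization}

Propositions \ref{rigid}, \ref{window} and \ref{stable} are proved in \S\S2, 3 and 4
respectively. Section 5 contains the examples, and \S6 the proof of
Corollary~\ref{quasi}. Constants depend only on $(M,g)$. We fix $C_0$ so that the
first and second derivatives of $\Phi_t$ are bounded by $e^{C_0T}$ whenever
$T\ge1$ and $|t|\le T$.

\section{Propagation of almost looping}

We need a standard kind of estimate for analytic functions that are small on a
measurable set (cf.\ \cite{Ve}). We include a proof in order to track the exponent.

\begin{lemma}\label{remez}
Let $0<\beta,\delta\le1$. Let $f$ be holomorphic on
$\{z\in\C^d:|z|<8d\sigma/\beta\}$, real at real points, with $|f|\le1$. Suppose that
$|f|\le\delta$ on a subset $E$ of $B=\{z\in\R^d:|z|\le\sigma\}$ with
$|E|\ge\beta|B|$. Then $\sup_B|f|\le6\delta^\theta$, where
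$\theta=\log2/\log(8d/\beta)$.
\end{lemma}

\begin{proof}
Let $p$ be the Taylor polynomial of $f$ of degree $k$. Cauchy's estimates on complex
lines give $|f-p|\le(\beta/8d)^k$ on $B$. The Remez inequality of Brudnyi and
Ganzburg \cite{BG} states that $\sup_B|p|\le(4d|B|/|E|)^k\sup_E|p|$. Therefore
$\sup_B|f|\le(4d/\beta)^k\delta+2\cdot2^{-k}$. Take for $k$ the integer part of
$\log(1/\delta)/\log(8d/\beta)$. The right side is then at most
$3\cdot2^{-k}\le6\delta^\theta$.
\end{proof}

Fix $x$. For $(y,\zeta)\in S^*M$ with $d_g(x,y)<\iota$, write
\begin{equation}\label{vw}
v=\exp_y^{-1}x=p\,\zeta+w,\qquad p\in\R,\quad w\perp\zeta .
\end{equation}
The functions $|v|^2=d_g(x,y)^2$ and $|w|^2$ are real analytic in $(x,y,\zeta)$.

\begin{lemma}\label{cap}
There are constants $C_3,C\ge1$ and $0<c_3\le\frac12$ with the following property.
Let $T\ge1$, $0\le t\le T$, $\sigma=e^{-C_3T}$ and $\theta=c_3/T$. Let
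$B\subset S^*_xM$ be a cap of radius $\sigma$ that contains a direction $\xi$ with
$d_g(x,\gamma_\xi(t))\le\iota/4$. Let $f$ be $|v|^2\circ\Phi_t$ or
$|w|^2\circ\Phi_t$. If $f\le\delta$ on a subset of $B$ of measure at least
$2^{-n}e^{-T}|B|$, then $\sup_Bf\le C\delta^\theta$.
\end{lemma}

\begin{proof}
We take $C_3$ so large that $\sigma e^{C_0T}\le\iota/100$. Then the center $\xi_0$
of $B$ satisfies $d_g(x,\gamma_{\xi_0}(t))\le\iota/2$.

The geodesic vector field extends holomorphically, with bounded derivative, to a
neighborhood of $S^*M$ in a complexification. By Gronwall's inequality, a complex
trajectory starting within $s$ of $\xi_0$ stays within $e^{CT}s$ of the real one up
to time $T$, provided that $e^{CT}s$ is less than a fixed constant. It depends
holomorphically on its starting point. By compactness, $|v|^2$ and $|w|^2$ extend
holomorphically, with a uniform bound, to a complex ball of fixed radius about each
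real point with $d_g(x,y)\le\iota/2$.

Thus, in normal coordinates $z\in\R^{n-1}$ on the round sphere $S^*_xM$ centered at
$\xi_0$, the function $f$ is holomorphic and uniformly bounded for $|z|<e^{-C'T}$.
Here $C'$ does not depend on $C_3$. In these coordinates the given subset has
relative measure at least $\beta=c_ne^{-T}$. For large $C_3$ we have
$8(n-1)\sigma/\beta\le e^{-C'T}$, and Lemma~\ref{remez} applies to a fixed multiple
of $f$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{rigid}]
Since $\kappa$ is bounded, we may assume that $r\le\iota/10$. The looping time
depends on the direction, so we first show that it is nearly constant on one cap.

Fix $t_1\in I$. Put $(y,\zeta)=\Phi_{t_1}(\xi)$, and regard $v,p,w$ in \eqref{vw} as
functions of $\xi$. Suppose that $d_g(x,\gamma_\xi(t))\le r$ with $t\in I$. Then
$d_g(x,y)\le\iota/5$, and since $\gamma_\xi(t)=\exp_y((t-t_1)\zeta)$,
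\begin{equation}\label{near}
|v-(t-t_1)\zeta|\le Cr .
\end{equation}
In particular $|w|\le Cr$ on $\lcal_x(I,r)$. By averaging over centers, there is a
cap $B$ of radius $\sigma$ in which $\lcal_x(I,r)$ has relative measure at least
$e^{-T}$. On $B$ we have $d_g(x,y)\le\iota/4$, and Lemma~\ref{cap} gives
$|w|\le Cr^\theta$.

The Gauss lemma says that $\langle\zeta,d_\xi y\rangle=0$. Hence, on $B$,
$$\tfrac12\,d_\xi|v|^2=-\langle v,d_\xi y\rangle=-\langle w,d_\xi y\rangle
=O(e^{C_0T}r^\theta).$$
As $\sigma e^{C_0T}\le1$, the function $p^2=|v|^2-|w|^2$ oscillates by at most
$Cr^\theta$ on $B$. Either $p$ vanishes somewhere on $B$ or it has constant sign
there, and in both cases $p$ oscillates by at most $Cr^{\theta/2}$.

Choose $\xi_0\in B$ and $\ell\in I$ with $d_g(x,\gamma_{\xi_0}(\ell))\le r$. By
\eqref{near}, $|p(\xi_0)-(\ell-t_1)|\le Cr$. So
$|v-(\ell-t_1)\zeta|\le Cr^{\theta/2}$ throughout $B$. Applying $\exp_y$ gives
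\begin{equation}\label{start}
d_g(x,\gamma_\xi(\ell))^2\le Cr^\theta,\qquad\xi\in B .
\end{equation}

We now spread \eqref{start} over the sphere. Any direction can be reached by a chain
of caps $B=B_0,B_1,\dots,B_K$ of radius $\sigma$, with $K\le7/\sigma$ and with
consecutive centers at most $\sigma/2$ apart. Each overlap contains a cap of radius
$\sigma/2$, so it has relative measure at least $2^{-n}$. Let $\delta_k$ be the
supremum of $d_g(x,\gamma_\xi(\ell))^2$ on $B_k$. Lemma~\ref{cap} gives
$\delta_{k+1}\le C\delta_k^\theta$ as long as $\delta_k\le(\iota/4)^2$. Since
$\theta\le\frac12$, induction gives
$$\delta_k\le C'r^{\theta^{k+1}}\quad(k\le K),\qquad\text{provided that }
C'r^{\theta^{K+1}}\le(\iota/4)^2,$$
with $C'$ independent of $k$ and $T$. If the proviso fails, the bound for $\delta_K$
holds with a larger constant because $M$ has finite diameter. Finally,
$K\le7e^{C_3T}$ and $\theta=c_3/T$, so $\theta^{K+1}/2\ge\exp(-e^{C_1T})$ for
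large $C_1$.
\end{proof}

\section{Proof of the effective upper bounds}

The splitting into looping and non-looping directions used below follows
\cite{SZ1,SZ2}. Long-time versions of it, with much finer cutoffs, appear in
\cite{CG1,CG2}. The weight $\sqrt J$ goes back to Safarov \cite{Sa}. Our times are
short enough for the classical calculus to suffice.

We put
$$c=\frac1{2C_1},\qquad r=\exp\bigl(-(\log\la)^{3/4}\bigr),$$
and assume that $1\le T\le c\log_3\la$. For each fixed $C$ and large $\la$,
\begin{equation}\label{scales}
r\le\e_\la\le e^{-CT},\qquad r^{-CT}\le\la^{1/4}.
\end{equation}
Moreover $\exp(e^{C_1T})\le(\log\la)^{1/8}$ for large $\la$, so that
\begin{equation}\label{scales2}
C_1(2r)^{\exp(-e^{C_1T})}\le2C_1\exp\bigl(-(\log\la)^{5/8}\bigr)\le\e_\la .
\end{equation}

\subsection{Microlocal cutoffs}

Regard $a\in C^\infty(S^*M)$ as a homogeneous symbol of degree zero, cut off near
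the zero section. Let $\Op_0(a)$ be its left quantization in a fixed finite atlas,
with a fixed partition of unity. Then $R=I-\Op_0(1)$ is smoothing. We put
$\Op(a)=\Op_0(a)+\bar aR$, where $\bar a(y)$ is the mean of $a$ over $S^*_yM$. Thus
$\Op$ is linear, $\Op(1)=I$, and $(\Op(a)f)(x)$ depends on $a$ only through its
restriction to $S^*_xM$.

We use three standard facts, which hold for a fixed integer $D\ge1$. Sobolev norms
are defined by means of $P$, so that $e^{-itP}$ preserves them.
\begin{enumerate}
\item[(A)] For $\mu\ge0$ and $x\in M$,
$$\sum_{\la_j\in[\mu,\mu+1]}|\Op(a)e_j(x)|^2\le
C(1+\mu)^{n-1}\|a\|^2_{L^2(S^*_xM)}+C(1+\mu)^{n-2}\|a\|^2_{C^D}.$$
\item[(B)] $\Op(a)$ and $\Op(a)^*$ have norm at most $C\|a\|_{C^D}$ on $H^{\pm n}$.
\item[(C)] If $|s|\le1$ and $\supp b\cap\Phi_s(\supp a)=\emptyset$, then
$$\|\Op(b)e^{-isP}\Op(a)\|_{H^{-n}\to H^n}\le C\|a\|_{C^D}\|b\|_{C^D},$$
and the same holds with $\Op(a)^*$ in place of $\Op(a)$.
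\end{enumerate}
Fact (A) is the generalized local Weyl law; see \cite[Theorem 5.2.3]{So} and
\cite[\S2]{STZ}. It comes from a smoothed asymptotic formula whose remainder is a
Hermitian form in $a$. By the uniform boundedness principle, that remainder is
controlled by one $C^D$ norm. Fact (C) follows from Egorov's theorem. All terms in
the symbol expansion of $\Op(b)e^{-isP}\Op(a)e^{isP}$ vanish, and the remainder of
order $-2n$ is controlled by finitely many derivatives of $a$ and $b$.

Fix $x,\mu,I,\phi$ as in Proposition~\ref{window}. For $a,b\in C^\infty(S^*_xM)$,
extended in any way to $S^*M$, put
\begin{align*}
S(b,a)&=\sum_j\hat\phi(\la_j-\mu)\,\Op(b)e_j(x)\,\overline{\Op(a)e_j(x)}\\
&=\int\phi(t)e^{it\mu}\bigl(\Op(b)e^{-itP}\Op(a)^*\bigr)(x,x)\,dt .
\end{align*}
This does not depend on the extensions, and the sum to be estimated is $S(1,1)$.
Call $a$ \emph{admissible} if $0\le a\le1$ and $\|a\|_{C^D}\le r^{-3D}$.

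\begin{lemma}\label{pair}
For large $\la$ and admissible $a,b$,
\begin{equation}\label{CS}
|S(b,a)|\le C\la^{n-1}\bigl(\|a\|_{L^2}\|b\|_{L^2}+\la^{-1/4}\bigr).
\end{equation}
If in addition $\dist(\supp b,\Phi_t(\supp a))\ge r$ for all $t\in I$, then
\begin{equation}\label{apart}
|S(b,a)|\le C\la^{1/4}.
\end{equation}
\end{lemma}

\begin{proof}
Extend $a$ and $b$ to functions supported within $r^2$ of their original supports,
with $C^D$ norms at most $r^{-C}$. Since $|\hat\phi(s)|\le C(1+|s|)^{-n-1}$,
\eqref{CS} follows from the Cauchy--Schwarz inequality, (A) and \eqref{scales}.

For \eqref{apart}, fix $t\in I$ and let $\Sigma$ be the support of the extension of
$a$. The support of the extension of $b$ is at distance at least
$r-r^2-e^{C_0T}r^2\ge r/2$ from $\Phi_t(\Sigma)$. Put $K=\lceil T\rceil$, $s=t/K$ and
$$\delta_k=\tfrac r4\,(4e^{C_0})^{k-K},\qquad1\le k\le K .$$
By \eqref{scales}, $\delta_k\ge r^2$. Choose $a_k$ equal to one within $\delta_k/2$
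of $\Phi_{ks}(\Sigma)$ and supported within $\delta_k$ of that set, with
$\|a_k\|_{C^D}\le r^{-C}$. For $k\ge2$ the set $\Phi_s(\supp a_{k-1})$ lies within
$\delta_k/4$ of $\Phi_{ks}(\Sigma)$, so it misses $\supp(1-a_k)$.

Let $R_k=\Op(1-a_k)e^{-iksP}\Op(a)^*$, and take norms from $H^{-n}$ to $H^n$. By (C),
$\|R_1\|\le r^{-C}$. For $k\ge2$,
$$R_k=\bigl[\Op(1-a_k)e^{-isP}\Op(a_{k-1})\bigr]e^{-i(k-1)sP}\Op(a)^*
+\Op(1-a_k)e^{-isP}R_{k-1}.$$
So (B) and (C) give $\|R_k\|\le r^{-C}(1+\|R_{k-1}\|)$, and hence
$\|R_K\|\le r^{-CT}$. Finally,
$$\Op(b)e^{-itP}\Op(a)^*=\bigl[\Op(b)\Op(a_K)\bigr]e^{-itP}\Op(a)^*+\Op(b)R_K ,$$
where $b$ and $a_K$ have disjoint supports. This operator therefore has norm at most
$r^{-CT}\le\la^{1/4}$. Since $\delta_x$ is bounded in $H^{-n}$, its kernel at
$(x,x)$ is $O(\la^{1/4})$.
\end{proof}

\subsection{Analysis away from almost focal times}

Suppose that $I$ contains no $\e_\la$-focal time of $x$. By
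Proposition~\ref{rigid} and \eqref{scales2}, $|\lcal_x(I,2r)|<e^{-T}$.

Choose an admissible $a$ that equals one near $\lcal_x(I,r)$ and is supported within
$r^2$ of that set. Since $e^{C_0T}r^2\le r$, it is supported in $\lcal_x(I,2r)$, and
so $\|a\|_{L^2}\le e^{-T/2}$. For $t\in I$, the set $\Phi_t(\supp(1-a))$ is at
distance at least $r$ from $S^*_xM$. Lemma~\ref{pair} gives
$$|S(1,1)|\le|S(1,a)|+|S(1,1-a)|\le C\la^{n-1}e^{-T/2}.$$
This is the first case of Proposition~\ref{window}.

\subsection{Analysis near almost focal times}

Now suppose that $\kappa(x,\ell)\le\e_\la$ for some $\ell\in I$. Put
$\sigma=e^{-C_4T}$, where $C_4$ is a large constant. Cover $S^*_xM$ by
$O(\sigma^{1-n})$ caps $B_i$ of radius $\sigma$ and center $\xi_i$, with bounded
overlap. Let $\{a_i\}$ be a subordinate admissible partition of unity. Choose
admissible functions $b_i$ on $S^*_xM$ that equal one within $4\e_\la$ of
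$\Phi_\ell(B_i)$ and are supported within $5\e_\la$ of it.

Suppose that $\xi\in B_i$, $t\in I$, and $\Phi_t(\xi)$ is within $r$ of a point
$\zeta\in S^*_xM$. The geodesic $\gamma_\xi$ is minimizing on $I$, and both
$\gamma_\xi(t)$ and $\gamma_\xi(\ell)$ are within $\e_\la$ of $x$. Hence
$|t-\ell|\le2\e_\la$, and $\zeta$ is within $3\e_\la$ of $\Phi_\ell(\xi)$. In
particular $\zeta\notin\supp(1-b_i)$, so \eqref{apart} applies to $S(1-b_i,a_i)$.
Using \eqref{CS} for $S(b_i,a_i)$ and summing over $i$, we get
\begin{equation}\label{sumcaps}
|S(1,1)|\le C\la^{n-1}\Bigl(\sum_i\|a_i\|_{L^2}\|b_i\|_{L^2}
+\sigma^{1-n}\la^{-1/4}\Bigr).
\end{equation}
The last term in the parentheses is at most $e^{-T/2}$ for large $\la$.

It remains to bound the measure of $\supp b_i$. The differential of
$\Phi_\ell|_{S^*_xM}$ at $\xi_i$ has singular values
$s_1,\dots,s_{n-1}\in[e^{-C_0T},e^{C_0T}]$, whose product is $J_i=J(x,\ell,\xi_i)$.
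In normal coordinates on $S^*M$ centered at $\Phi_\ell(\xi_i)$, the set
$\Phi_\ell(B_i)$ lies within $Ce^{2C_0T}\sigma^2$ of a flat $(n-1)$-dimensional
solid ellipsoid with semi-axes $\sigma s_k$. Put $\sigma'=e^{-C_0T}\sigma$. For
large $C_4$ and $\la$, this error and $5\e_\la$ are at most $\sigma'$, while all the
semi-axes are at least $\sigma'$. So $\supp b_i$ is covered by
$C\prod_k(\sigma s_k/\sigma')$ balls of radius $C\sigma'$. Each ball meets $S^*_xM$
in a set of measure $O((\sigma')^{n-1})$. Thus $|\supp b_i|\le C\sigma^{n-1}J_i$.

The bounds for $\Phi_\ell$ also give $|d_\xi\log J|\le e^{CT}$. So for large $C_4$
we have $J\ge J_i/2$ on $B_i$, and
$$\sum_i\|a_i\|_{L^2}\|b_i\|_{L^2}\le C\sum_i\sigma^{n-1}\sqrt{J_i}
\le C\sum_i\int_{B_i}\sqrt J\,d\xi\le Cm(x,\ell).$$
With \eqref{sumcaps}, this completes the proof of Proposition~\ref{window}.

\subsection{The remainder in the Weyl law}\label{secweyl}

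Assume that $\Theta_T(x,\e_\la)=0$. Choose an even real $\psi\in\mathcal S(\R)$ with
$\hat\psi=1$ on $[-\frac14,\frac14]$ and
$\supp\hat\psi\subset(-\frac12,\frac12)$. Put $\psi_T(s)=T\psi(Ts)$ and
$N=N(x,\cdot)$. Then
$$N*\psi_T(\la)-N*\psi_{\iota/2}(\la)=\sum_j\hat F(\la_j-\la)e_j(x)^2,\qquad
F(t)=\frac{\hat\psi(t/T)-\hat\psi(2t/\iota)}{2\pi it}.$$
The function $F$ is supported in $\iota/8\le|t|\le T/2$, is uniformly bounded in
$C^{n+1}$, and satisfies $F(-t)=\overline{F(t)}$. Split it by the partition
$\{h_k\}$ of \S\ref{outline}. Only terms with $|k|\ge2$ occur, and their intervals
contain no $\e_\la$-focal time. By Proposition~\ref{window} the sum is
$O(Te^{-T/2}\la^{n-1})=O(\la^{n-1}/T)$.

The subprincipal symbol of $P$ vanishes, so the short-time expansion
\cite[Proposition 2.1]{DG} reads
$$(dN*\psi_{\iota/2})(\mu)=(2\pi)^{-n}n\omega_n\mu^{n-1}+O(\mu^{n-3}),
\qquad\mu\to+\infty,$$
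with rapid decay as $\mu\to-\infty$, uniformly in $x$. Integrating gives
$$N*\psi_{\iota/2}(\la)=(2\pi)^{-n}\omega_n\la^n+O(\la^{n-2}\log\la).$$
Finally, \eqref{clustermu} for $|s|\le T$ and \eqref{univ} for $|s|>T$ give
$$|N(\la)-N(\la-s/T)|\le C(1+|s|)^n\la^{n-1}/T .$$
Integrating against $|\psi(s)|$ shows that $N(\la)-N*\psi_T(\la)=O(\la^{n-1}/T)$.
This proves \eqref{weyl} and completes the proof of Theorem~\ref{main}.

\section{Topological obstructions to almost focal times}

Let $\varpi$ be the canonical contact form on $S^*M$. A \emph{positive Legendrian
isotopy} is a smooth family of embeddings $j_t:S^{n-1}\to S^*M$ with
$j_t^*\varpi=0$ and $\varpi(\partial_tj_t)>0$. An example is $\Phi_t|_{S^*_xM}$. We
use the following theorem of Frauenfelder, Labrousse and Schlenk
\cite[Theorem 1.13]{FLS}; see also \cite{Da}.

\smallskip
\emph{Let $M$ be closed, connected and of dimension at least two. If a positive
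Legendrian isotopy starts and ends at the same fibre $S^*_xM$, then $\pi_1(M)$ is
finite and the universal cover has the integral cohomology ring of a compact rank
one symmetric space.}
\smallskip

\begin{proof}[Proof of Proposition~\ref{stable}]
Suppose that $\iota\le\ell\le T$ and $\kappa(x,\ell)\le\e=e^{-C_2T}$, where $C_2$ is
large. We shall close up the geodesic flow to such an isotopy, contradicting
\eqref{top}.

Take normal coordinates $y$ at $x$. Describe a unit covector over the coordinate
ball by $(y,\omega)$, where $\omega\in S^{n-1}$ is its Euclidean normalization. Then
$\varpi$ is a positive multiple of $\omega\cdot dy$. For
$t\in I=[\ell-4\e,\ell-3\e]$ write $\Phi_t(\xi)=(y(t,\xi),\omega(t,\xi))$. We have
$2\e\le|y|\le5\e$.

We claim first that $\omega(t,\cdot)$ is a diffeomorphism. The second derivatives of
$y$ in $\xi$ are $O(e^{2C_0T})$. Landau's inequality
$\|f'\|_\infty^2\le2\|f\|_\infty\|f''\|_\infty$, applied along great circles, gives
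$|d_\xi y|\le C\e^{1/2}e^{C_0T}$. On the other hand, $\Phi_{-t}$ has Lipschitz
constant at most $e^{C_0T}$. Therefore, for a constant $c'>0$,
$$|\omega(t,\xi)-\omega(t,\xi')|\ge
\bigl(c'e^{-C_0T}-C\e^{1/2}e^{C_0T}\bigr)\,|\xi-\xi'| .$$
The factor on the right is positive for large $C_2$. So $\omega(t,\cdot)$ is an
injective immersion between spheres of the same dimension, which proves the claim.

Next, $\omega\cdot y<0$ for $t\in I$. Indeed, $d_g(x,\gamma_\xi(\cdot))^2$ is convex
on $[t,\ell]$, since this segment lies in a small ball about $x$. It is at least
$4\e^2$ at $t$ and at most $\e^2$ at $\ell$, so its derivative at $t$ is negative.
By the Gauss lemma that derivative is a positive multiple of $\omega\cdot y$.

Choose a smooth nonincreasing function $f$ on $I$ that equals one near the left
endpoint, vanishes only at the right endpoint, and has $f'<0$ there. Put
$j_t=\Phi_t|_{S^*_xM}$ for $0\le t\le\ell-4\e$, and
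$$j_t(\xi)=\bigl(f(t)y(t,\xi),\,\omega(t,\xi)\bigr),\qquad t\in I .$$
By the claim, each $j_t$ is an embedding and the last one has image $S^*_xM$. They
are Legendrian because $\omega\cdot d_\xi(fy)=f\,\omega\cdot d_\xi y=0$. The isotopy
is positive because
$$\omega\cdot\partial_t(fy)=f\,\omega\cdot\partial_ty+f'\,\omega\cdot y>0 .$$
This is the required contradiction.
\end{proof}

\section{$\Omega(\la^{\frac{n-1}2})$ bounds on manifolds without poles}

We prove Theorem~\ref{example} by twisting the round metric $g_0$ along a circle
action. Metrics of this form were used by Gordon \cite{Go} and Schueth \cite{Sch} to
construct isospectral spheres, and the fact that the twist does not affect invariant
functions is part of their method.

Put $k=n-1\ge2$ and $S^n=\{(z,y)\in\C\times\R^k:|z|^2+|y|^2=1\}$. Let $\varsigma=0$
if $k$ is even and $\varsigma=1$ if $k$ is odd. Define
$$A=\sum_{1\le i\le k/2}y_{2i-1}\,dy_{2i}+\frac\varsigma3\,y_k^3\,dy_1,\qquad
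\Omega=\sum_{1\le i\le k/2}dy_{2i-1}\wedge dy_{2i},$$
so that $dA=\Omega+\varsigma y_k^2\,dy_k\wedge dy_1$. Choose $\alpha>0$, as small as
desired, with $\sqrt{4+\alpha^2}$ irrational. The metric is the restriction to $S^n$
of
\begin{equation}\label{metric}
g=|dz+i\alpha zA|^2+|dy|^2 .
\end{equation}

\subsection{Eigenfunctions}

Let $Z$ generate the rotations $z\mapsto e^{i\vartheta}z$. Then $g$ is the pullback
of $g_0$ by the bundle map $V\mapsto V+\alpha A(V)Z$. This map is unipotent because
$A(Z)=0$. So $g$ is a real analytic metric with the same volume element as $g_0$,
and $|\xi|_g=|\xi-\alpha\,\xi(Z)A|_{g_0}$ for covectors $\xi$. If $Zf=0$, then for
every smooth $u$
$$\langle df,du\rangle_g=\langle df,du\rangle_{g_0}
-\alpha\,(Zu)\langle df,A\rangle_{g_0}.$$
The last term has integral zero, since $\langle df,A\rangle_{g_0}$ and the volume
element are invariant under $Z$. Hence $\Delta_gf=\Delta_{g_0}f$.

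The zonal harmonics centered at a point of the axis $\{z=0\}\cong S^{n-2}$ depend
only on $y$. They are therefore eigenfunctions of $\Delta_g$, with unchanged
eigenvalues and norms. The normalized zonal harmonic of degree $l$ has
$\la^2=l(l+n-1)$, and its value at the center is asymptotic to a positive multiple
of $l^{\frac{n-1}2}$. This proves (1).

\subsection{Horizontal geodesics}

Write $z=se^{i\vartheta}$ with $(s,y)\in S^k$, allowing $s$ to have either sign. Then
\begin{equation}\label{KK}
g=ds^2+|dy|^2+s^2(d\vartheta+\alpha A)^2 .
\end{equation}
Let $q=(q_0,p)$ and $u=(u_0,v)$ be orthogonal unit vectors in $\R\times\R^k$, with
$(q_0,u_0)\ne(0,0)$. Consider the curve
\begin{equation}\label{horiz}
(s,y)=q\cos t+u\sin t,\qquad\dot\vartheta=-\alpha A(\dot y).
\end{equation}
Where $s\ne0$, it is the horizontal lift of a geodesic under a Riemannian
submersion. The zeros of $s$ are isolated, so it is a geodesic of $g$ for all $t$.
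It satisfies
\begin{equation}\label{hol}
y(t+2\pi)=y(t),\qquad z(t+2\pi)=e^{-i\alpha H}z(t),
\end{equation}
where $H=\oint A$ is taken over one period of $y$. By Stokes' theorem,
\begin{equation}\label{H}
H=\pi\,\Omega(p,v)+\frac{\varsigma\pi}4(p_k^2+v_k^2)(p_kv_1-p_1v_k).
\end{equation}

\begin{lemma}\label{nonconst}
If $p\ne0$, then $H$ is a nonconstant function of $u$ on the unit sphere of $q^\perp$.
\end{lemma}

\begin{proof}
Since $H$ is odd in $u$, it suffices to show that it does not vanish identically.
The linear forms
$$X(u)=p_kv_1-p_1v_k,\qquad Y(u)=4\,\Omega(p,v)+\varsigma p_k^2X(u)$$
vanish at $u=q$. So if either vanishes on $q^\perp$, it vanishes on all of
$\R^{k+1}$. For even $k$ we have $H=\pi Y/4$, and $Y\ne0$ because $\Omega$ is
nondegenerate.

Let $k$ be odd and suppose that $H\equiv0$. Then $|u|^2Y=-v_k^2X$ on $q^\perp$. The
polynomial $|u|^2$ is irreducible over $\R$ on $q^\perp$, so it cannot divide a
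nonzero product of real linear forms. Hence $Y=0$, and either $v_k$ or $X$ vanishes
on $q^\perp$. In the first case $p=\pm(0,\dots,0,1)$, and then $Y=\pm v_1\ne0$. In
the second case $p_k=0$ and $\Omega(p,\cdot)=0$, which forces $p=0$. Both are
contradictions.
\end{proof}

At a point $(0,p)$ of the axis, the tangent space is $\C\oplus p^\perp$ and $g=g_0$.
Every unit vector $(\zeta,v)$ with $\zeta\ne0$ is the initial velocity of a geodesic
\eqref{horiz}, which first returns to $(0,p)$ at time $2\pi$. By continuity the
point is self-focal, and by \eqref{hol}
$$\eta(\zeta,v)=(e^{-i\alpha H}\zeta,\,v),$$
where $H$ depends only on $p$ and $v$. This map rotates each circle $v=\text{const}$,
so it preserves surface measure. It has infinite order, since $H$ is continuous and
nonconstant on a connected sphere. This proves (3).

\subsection{Absence of poles}

Suppose that the closed geodesics through some point $x$ have positive measure. We
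first show that
\begin{equation}\label{pole}
\Phi_L=\mathrm{Id}\ \text{ on } S^*_xM\quad\text{for some } L>0 .
\end{equation}
Let $I\subset(0,\infty)$ be a short compact interval on which $\kappa(x,\cdot)$ has
no zero. Proposition~\ref{rigid}, with $T$ large and $r\to0$, shows that
$|\lcal_x(I,0)|=0$. So almost every closed geodesic through $x$ has a period in the
countable zero set of $\kappa(x,\cdot)$. For some $L$ in this set, $\Phi_L$ fixes a
set of directions of positive measure, and \eqref{pole} follows by analyticity.

Write $x=(q_0e^{i\vartheta_0},p)$, and suppose first that $p\ne0$. Along the
geodesics \eqref{horiz}, $y(t)$ has least period $2\pi$. Hence $L=2\pi\nu$ for an
integer $\nu\ge1$. By \eqref{hol}, $\alpha\nu H\in2\pi\Z$ for a dense set of $u$ in
the unit sphere of $q^\perp$. This sphere is connected because $k\ge2$. So $H$ is
constant, contrary to Lemma~\ref{nonconst}.

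If $p=0$, then $x$ lies on the closed geodesic $y=0$, $\vartheta=\vartheta_0+t$, and
again $L=2\pi\nu$. Near this geodesic $s^2=1-|y|^2$, and the momentum
$b=s^2(\dot\vartheta+\alpha A(\dot y))$ is conserved. Write $A=\sum A_j\,dy_j$. Up to
cubic terms in $y$ and its derivatives, the Euler--Lagrange equations of \eqref{KK}
are
$$\ddot y_i+b^2y_i=\alpha b\sum_j(\partial_iA_j-\partial_jA_i)\dot y_j .$$
Linearize at $y=0$, $b=1$. The component $W=y_1+iy_2$ of a Jacobi field then solves
$\ddot W+i\alpha\dot W+W=0$. For the field that vanishes at $t=0$ and has initial
derivative $\partial_{y_1}$, it is a nonzero multiple of
$$e^{-i\alpha t/2}\sin\bigl(\tfrac t2\sqrt{4+\alpha^2}\bigr).$$
This field arises by varying the initial unit direction at $x$, so \eqref{pole}
forces it to vanish at $t=2\pi\nu$. That is impossible, since $\sqrt{4+\alpha^2}$ is
irrational. This proves (2) and completes the proof of Theorem~\ref{example}.

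\section{Bounds for quasi-modes}

We prove Corollary~\ref{quasi}. Write $u=\sum u_je_j$ and put
$w_j=1+T^2(\la_j-\la)^2$. Since $|\la_j-\la|\le\la^{-1}|\la_j^2-\la^2|$,
$$\sum_jw_j|u_j|^2\le\|u\|^2_{L^2}+T^2\la^{-2}\|(\Delta+\la^2)u\|_{L^2}^2 .$$
Apply \eqref{sup3} to intervals of length $1/T$ covering $[\la-1,\la+1]$, and
\eqref{univ} to unit intervals covering the rest of $[0,2\la]$. This gives
$$\sum_{\la_j\le2\la}w_j^{-1}e_j(x)^2\le
C\la^{n-1}\Bigl(\frac1T\sum_{\nu\in\Z}\frac1{1+\nu^2}
+\frac1{T^2}\sum_{\nu\ge1}\frac1{\nu^2}\Bigr)\le\frac{C\la^{n-1}}T .$$
The corollary follows from the Cauchy--Schwarz inequality.

\end{document}
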